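\documentclass[11pt]{amsart}
\usepackage{amsfonts, amsthm, amsmath, amssymb}
\usepackage[margin=1in]{geometry}

\def\C{\mathbb{C}}
\def\HH{\mathfrak{H}}
\def\MM{\mathbb{M}}
\def\Q{\mathbb{Q}}
\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\h{\mathfrak{h}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Tr}{\operatorname{Tr}}

\newtheorem{thm}{Theorem}[section]
\newtheorem*{thmm}{Theorem}
\newtheorem*{conj}{Conjecture}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\begin{document}

\title{Generalized moonshine for Conway's group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the analogue of Norton's generalized moonshine conjecture for Conway's group $Co_0$. For every commuting pair of elements, the corresponding trace function of the Conway moonshine module is constant or a Hauptmodul. We also show that the nonconstant functions are obtained from those of the monster by a rational change of variable.

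The proof rests on a genus zero theorem for all holomorphic vertex operator algebras of central charge 24. If two commuting automorphisms of finite order fix no vector of weight one, then their trace function is constant or a Hauptmodul. We attach to the pair a Borcherds product on two half-planes whose exponents are dimensions of vector spaces, and deduce from Liouville's theorem that it is a difference of functions of one variable. The argument uses neither infinite dimensional Lie algebra denominators nor a list of conjugacy classes.
\end{abstract}

\maketitle

\tableofcontents

\section*{Introduction}

This paper concerns the genus zero property of modular functions attached to commuting pairs of automorphisms. We show that this property is forced by the absence of poles in an automorphic infinite product, and we use this to prove generalized moonshine for Conway's group.

Write $\HH$ for the upper half-plane, $e(x)=e^{2\pi i x}$, $p=e(\sigma)$ and $q=e(\tau)$. By a \emph{Hauptmodul} we mean a holomorphic function on $\HH$ that generates the function field of the compactified quotient by a discrete group containing some $\Gamma(N)$. The first example is $J(\tau)=\sum c(n)q^n=q^{-1}+196884q+\cdots$, which satisfies the Koike--Norton--Zagier identity
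\[ p^{-1}\prod_{m>0,\ n\in\Z}(1-p^mq^n)^{c(mn)}=J(\sigma)-J(\tau). \]
Suppose we knew only that the left side is a modular function of two variables whose divisor is given by the exponents. These are non-negative, so there are no poles in $\HH\times\HH$. The polar part at $\sigma=i\infty$ does not depend on $\tau$. Liouville's theorem then shows that the product is a function of $\sigma$ minus a function of $\tau$. Our proof is an elaboration of this remark.

Let $Co_0$ be the automorphism group of the Leech lattice $\Lambda$. Conway and Norton \cite{CN79} and Queen \cite{Q81} found that this group has a moonshine of its own. Duncan and Mack-Crane \cite{DMC15}, building on \cite{D07}, realized it by a vertex operator superalgebra $V^{s\natural}$ of central charge 12. The group $Co_0$ acts on $V^{s\natural}$, with $-1$ acting by parity, and the graded supertrace of $h\in Co_0$ is
\[ q^{-1/2}\prod_{n>0}\det(1-hq^{n-1/2})+\Tr h . \]
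One checks from the list of conjugacy classes that all of these functions are Hauptmoduln.

For the monster $\MM$, Norton \cite{N87} conjectured that moonshine extends from single elements to commuting pairs, and Carnahan proved this in a series of papers ending with \cite{C16}. The corresponding statement for $Co_0$ is as follows. For $g\in Co_0$, let $V^{s\natural}(g)$ be the irreducible module twisted by the product of $g$ and the parity involution, so that $V^{s\natural}(-1)=V^{s\natural}$. The centralizer of $g$ acts projectively on it. For $h$ in this centralizer, let $Z^s(g,h,\tau)$ be the supertrace of a lift of $h$ times $q^{L_0-1/2}$.

\begin{conj}
The functions $Z^s(g,h,\tau)$, taken up to nonzero constant factors, have the following properties.
\begin{enumerate}
\item Each is constant or a Hauptmodul.
\item They are invariant under simultaneous conjugation of $g$ and $h$.
\item $Z^s(g,h,\frac{a\tau+b}{c\tau+d})=Z^s(g^ah^c,g^bh^d,\tau)$ for all $\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)\in SL_2(\Z)$.
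\item $Z^s(g,h,\tau)$ is the supercharacter of $V^{s\natural}$ only when $(g,h)=(-1,1)$.
\end{enumerate}
\end{conj}

The substance is in the first assertion. To our knowledge it has not been proved before. The closest results are these.
\begin{itemize}
\item Duncan and Mack-Crane treat $g=\pm1$, and so cover the $SL_2(\Z)$-orbits of the pairs $(\pm1,h)$. Queen's tables also include the centralizers of a few other fixed-point-free elements.
\item Carnahan \cite{C18} identified certain cyclic orbifolds of the Leech lattice vertex operator algebra $V_\Lambda$ with the monster vertex operator algebra $V^\natural$, and attached rank two Lie algebras to elements of $Co_0$.
\item Harrison, Paquette and Volpato \cite{HPV19} constructed a Borcherds superalgebra from Conway moonshine, and suggested that it might lead to an explanation of the genus zero property.
\end{itemize}

Our method comes from Carnahan's paper \cite{C12}. There a finite Fourier transform turns the trace functions of a cyclic group into a vector-valued modular function whose coefficients are multiplicities, and Borcherds's lift \cite{B98} turns this function into an infinite product on $\HH\times\HH$. In \cite{C12} the traces are already known to be Hauptmoduln, and this is used to evaluate the product. We apply the construction to a group with two generators and reverse the implication. The multiplicities are non-negative, the cusps correspond to holomorphic vertex operator algebras of central charge 24, and the Liouville argument above evaluates the product. The genus zero property is then read off from its divisor.

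Several ingredients have precedents. Tuite \cite{T95} related the cusps of monstrous functions to orbifolds, and argued for the genus zero property assuming the uniqueness of $V^\natural$. Paquette, Persson and Volpato \cite{PPV16} gave a string-theoretic account in which the cusps of Carnahan's products are orbifolds, and in which the products are evaluated by denominator identities. The passage from the characters of a holomorphic vertex operator algebra to a holomorphic product is used in higher dimension in \cite{DSW23} and \cite{SWW23}.

\section{Main results}

Throughout, vertex operator algebras are simple, rational, $C_2$-cofinite, self-dual and of CFT type. For a holomorphic one $V$, we write $Z_V(g,h,\tau)$ for the graded trace of a lift of $h$ on the irreducible $g$-twisted module.

\begin{thmm} (Theorem \ref{thm:voa})
Let $V$ be a holomorphic vertex operator algebra of central charge $24$. Let $g$ and $h$ be commuting automorphisms of finite order with no common nonzero fixed vector in $V_1$. Then $Z_V(g,h,\tau)$ is constant or a Hauptmodul. It is constant if $\dim V_1>24$.
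\end{thmm}

For $V=V^\natural$ this is the theorem of Borcherds \cite{B92} and Carnahan \cite{C16}, with a different proof. The case $V=V_\Lambda$ leads to our main application.

\begin{thmm} (Theorem \ref{thm:conway})
The generalized moonshine conjecture for $Co_0$ is true.
\end{thmm}

\begin{thmm} (Theorem \ref{thm:monster})
If $Z^s(g,h,\tau)$ is not constant, then it equals $c_1Z_{V^\natural}(g',h',\gamma\tau)+c_2$ for some commuting $g',h'\in\MM$, some $\gamma\in GL_2^+(\Q)$ and some constants $c_1,c_2$.
\end{thmm}

\section{Summary}

Section 3 is about modular functions alone. We isolate three conditions on a vector-valued modular function, show that they force its Borcherds product to separate variables, and deduce a genus zero theorem. In section 4 we verify the conditions for the characters of a fixed point subalgebra. In section 5 we show that each function $Z^s(g,h,\tau)$ is constant or differs by a constant from the reciprocal of a trace function of $V_\Lambda$. Section 6 lists some questions.

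\section{Automorphic infinite products}

We attach a lattice of signature $(2,2)$ to each function that we wish to study. The function then appears as the ratio of the first two coefficients of a Borcherds product at one cusp. The other cusps supply the constraints.

\subsection{Vector-valued functions}

Let $D$ be a finite abelian group with a quadratic form $Q:D\to\Q/\Z$ whose bilinear form $(\gamma,\delta)=Q(\gamma+\delta)-Q(\gamma)-Q(\delta)$ is nondegenerate. A subgroup $H$ is \emph{Lagrangian} if $Q|_H=0$ and $H=H^\perp$. We assume that such a subgroup exists, so $|D|=|H|^2$.

A \emph{modular function of type $D$} is a family of holomorphic functions
\[ F_\gamma(\tau)=\sum_{n\in Q(\gamma)+\Z,\ n\gg-\infty}c_\gamma(n)q^n\qquad(\gamma\in D) \]
on $\HH$ that satisfy $F_\gamma(-1/\tau)=|D|^{-1/2}\sum_\delta e(-(\gamma,\delta))F_\delta(\tau)$.

\begin{defn}
A modular function $F$ of type $D$ is \emph{admissible} if:
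\begin{enumerate}
\item every $c_\gamma(n)$ is a non-negative integer;
\item $c_0(0)=0$;
\item for every Lagrangian $H$ we have $\sum_{\gamma\in H}F_\gamma=J+d_H$, where $d_H=0$ or $d_H\ge24$.
\end{enumerate}
For a Lagrangian $H$ and elements $\xi_1,\xi_2\in D$ that generate $D/H$, put
\[ Z_{H,\xi_1,\xi_2}=\sum_{\gamma\in\xi_1+H}e((\gamma,\xi_2))F_\gamma . \]
\end{defn}

For $D=\Z/N\Z\times\Z/N\Z$ with the hyperbolic form, the last formula is the inverse Fourier transform of \cite{C12}.

\subsection{Lattices of matrices}

Let $U$ be the space of rational $2\times2$ matrices, with coordinates and quadratic form
\[ \lambda=(m,n,r,s)=\begin{pmatrix}-n&m\\ r&s\end{pmatrix},\qquad Q(\lambda)=-\det\lambda=mr+ns . \]
It has signature $(2,2)$. We identify $\HH\times\HH$ with its symmetric domain by sending $(\sigma,\tau)$ to the line through the isotropic vector $v=(\tau,1,\sigma,-\sigma\tau)$. Then
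\[ (\lambda,v)=\begin{pmatrix}\sigma&1\end{pmatrix}\lambda\begin{pmatrix}\tau\\1\end{pmatrix}. \]
If $Q(\lambda)<0$, the divisor $\lambda^\perp$ is the curve $\sigma=(r\tau+s)/(n\tau-m)$. This is the graph of an element of $GL_2^+(\Q)$.

For $\kappa\in\mathbb{P}^1(\Q)$, let $I_\kappa$ be the isotropic plane of matrices killed on the left by a row vector representing $\kappa$. Thus $I_\infty=\{m=n=0\}$.

A \emph{$D$-lattice} is an even lattice $M\subset U$ of rank four together with an isometry $M^\vee/M\cong D$. Let $H_\kappa(M)\subset D$ be the image of $M^\vee\cap I_\kappa$. We call $M$ \emph{normalized} if $M\cap I_\infty=\{(0,0,r,s):r,s\in\Z\}$. In that case $(m,n)$ maps $M^\vee$ onto $\Z^2$. A \emph{marking} of a normalized lattice is a pair $\xi_1,\xi_2\in D$ represented by vectors with $(m,n)=(1,0)$ and $(0,1)$.

\begin{lem}\label{lem:lattice}
Each subgroup $H_\kappa(M)$ is Lagrangian. Conversely, if $H$ is Lagrangian and $\xi_1,\xi_2$ generate $D/H$, then there is a normalized $D$-lattice $M$ with $H_\infty(M)=H$ and marking $\xi_1,\xi_2$.
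\end{lem}
\begin{proof}
Clearly $Q$ vanishes on $H_\kappa(M)$. Suppose $\lambda\in M^\vee$ pairs integrally with $M^\vee\cap I_\kappa$. This sublattice is primitive in $M^\vee$, so some $\mu\in M$ has the same pairings with it. Then $\lambda-\mu\in I_\kappa^\perp=I_\kappa$. This proves the first assertion.

For the converse, choose rational numbers $a_{ij}$ with
\[ Q(m\xi_1+n\xi_2)\equiv a_{11}m^2+a_{12}mn+a_{22}n^2 \pmod\Z . \]
The map $\chi\mapsto((\chi,\xi_1),(\chi,\xi_2))$ embeds $H$ in $(\Q/\Z)^2$, because $H,\xi_1,\xi_2$ generate $D$. Let $P\subset\Q^2$ be the inverse image of this subgroup, so that $P/\Z^2\cong H$. Put
\[ L=\Z(1,0,a_{11},a_{12})\oplus\Z(0,1,0,a_{22})\oplus\{(0,0,r,s):(r,s)\in P\}. \]
Define a surjection $L\to D$ by sending the first two generators to $\xi_1,\xi_2$ and the last summand onto $H$. It preserves $Q$ modulo $\Z$, since
\[ Q(m,n,a_{11}m+r,a_{12}m+a_{22}n+s)=a_{11}m^2+a_{12}mn+a_{22}n^2+mr+ns . \]
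Hence its kernel $M$ is even, and $L\subset M^\vee$. Relative to the unimodular lattice $\Z^4$, the lattice $L$ has covolume $1/|H|$ and $M$ has covolume $|D|/|H|=|H|$. So $L=M^\vee$. The remaining properties hold by construction.
\end{proof}

\subsection{Expansions at cusps}

We use the following case of Borcherds's theorem. Let $E_2=1-24q-\cdots$ be the Eisenstein series of weight two.

\begin{thm}[{\cite[Theorems 13.3 and 10.4]{B98}}]\label{thm:borcherds}
Let $F$ be a modular function of type $D$ with integer coefficients and $c_0(0)=0$. To each $D$-lattice $M$ is attached a meromorphic function $\Phi_M$ on $\HH\times\HH$, canonically up to a nonzero constant factor, with the following properties.
\begin{enumerate}
\item An isometry of $M$ that preserves the domain and acts trivially on $D$ multiplies $\Phi_M$ by a constant of absolute value one.
\item The divisor of $\Phi_M$ is a locally finite sum of curves $\lambda^\perp$ with $\lambda\in M^\vee$ and $Q(\lambda)<0$. Each multiplicity is a sum of coefficients $c_\gamma(n)$.
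\item If $M$ is normalized, then on a region $\Im\tau>R$, $\Im\sigma>R\,\Im\tau$ we have
\[ \Phi_M(\sigma,\tau)=Cp^aq^b\prod_\lambda\bigl(1-e(s)p^mq^r\bigr)^{c_\lambda(mr)} . \]
The product is over $\lambda=(m,0,r,s)\in M^\vee$ with $0\le s<1$ and with $m>0$ or $m=0<r$. Here $C\neq0$, the number $b$ is real, and $24a$ is the constant term of $E_2\sum_{\gamma\in H_\infty(M)}F_\gamma$.
\end{enumerate}
\end{thm}

In Borcherds's notation, (3) is the expansion at the isotropic vector $z=(0,0,0,1)$, in the Weyl chamber whose closure contains $(0,0,1,0)$. The numbers $a$ and $b$ are the coordinates of the Weyl vector, as in \cite[Section 3.4]{C12}.

From now on $F$ is admissible. By (2), $\Phi_M$ is then holomorphic.

\begin{lem}\label{lem:expansion}
Let $M$ be normalized, with marking $\xi_1,\xi_2$. Put $H=H_\infty(M)$. Then
\[ \Phi_M(\sigma,\tau)=p^{d_H/24-1}\sum_{m\ge0}\phi_m(\tau)p^m \]
on $\HH\times\HH$, where the $\phi_m$ are holomorphic and $\phi_0\neq0$. The ratio $\phi_1/\phi_0$ is a nonzero constant multiple of $Z_{H,\xi_1,\xi_2}$. If $d_H=0$, then $\phi_0$ is constant.
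\end{lem}
\begin{proof}
The constant term of $E_2(J+d_H)$ is $d_H-24$, so $a=d_H/24-1$. By analytic continuation, $p^{-a}\Phi_M$ has period one in $\sigma$. Its Fourier coefficients of negative index vanish for large $\Im\tau$, hence everywhere. This gives the expansion.

The coefficient $\phi_0$ is $Cq^b$ times the factors with $m=0$. The factors with $m=1$ give
\[ \phi_1/\phi_0=-\sum_{\lambda=(1,0,r,s)}e(s)c_\lambda(r)q^r . \]
These $\lambda$ correspond bijectively to the pairs $(\gamma,r)$ with $\gamma\in\xi_1+H$ and $r\in Q(\gamma)+\Z$. If $(0,1,r_2,s_2)$ represents $\xi_2$, then $(\gamma,\xi_2)\equiv r_2+s$. So $\phi_1/\phi_0=-e(-r_2)Z_{H,\xi_1,\xi_2}$.

If $d_H=0$, non-negativity gives $c_\gamma(0)=0$ for all $\gamma\in H$. The factors with $m=0$ are then trivial, and $\phi_0=Cq^b$. For suitable $N$, the group $\Gamma(N)\times\Gamma(N)$, acting by $\lambda\mapsto\alpha^t\lambda\beta$, preserves $M$ and acts trivially on $D$. By Theorem \ref{thm:borcherds}(1), $|\phi_0|$ is invariant under $\Gamma(N)$. Hence $b=0$.
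\end{proof}

\begin{lem}\label{lem:cusp}
Let $M$ be a $D$-lattice and $\kappa\in\mathbb{P}^1(\Q)$. There are $\alpha,\beta\in GL_2^+(\Q)$ with $\alpha\infty=\kappa$, and a normalized $D$-lattice $M'$ with $H_\infty(M')=H_\kappa(M)$, such that
\[ \Phi_{M'}(\sigma,\tau)=\Phi_M(\alpha\sigma,\beta\tau). \]
The transposed lattice satisfies $\Phi_{M^t}(\sigma,\tau)=\Phi_M(\tau,\sigma)$.
\end{lem}
\begin{proof}
If $\det\alpha\det\beta=1$, then $\lambda\mapsto\alpha^t\lambda\beta$ is an isometry of $U$. The formula for $(\lambda,v)$ shows that $M'=\alpha^tM\beta$ has the stated product, and this isometry takes $I_{\alpha\infty}$ to $I_\infty$. Choose $\alpha_0\in SL_2(\Z)$ with $\alpha_0\infty=\kappa$, and choose $\beta\in GL_2^+(\Q)$ taking the lattice $\alpha_0^tM\cap I_\infty$ to $\Z^2$. Then $\alpha=\alpha_0\operatorname{diag}(1/\det\beta,1)$ makes $M'$ normalized. Transposition is an isometry that exchanges $\sigma$ and $\tau$.
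\end{proof}

\subsection{Separation of variables}

\begin{prop}\label{prop:separate}
For every $D$-lattice $M$ there are holomorphic functions $f_1,f_2$ on $\HH$ with
\[ \Phi_M(\sigma,\tau)=f_1(\sigma)-f_2(\tau). \]
The function $f_1$ is unbounded at the cusp $\kappa$ if and only if $d_{H_\kappa(M)}=0$.
\end{prop}
\begin{proof}
Fix $\tau,\tau'\in\HH$ and put $u(\sigma)=\Phi_M(\sigma,\tau)-\Phi_M(\sigma,\tau')$. We examine $u$ at a cusp $\kappa$ by means of Lemmas \ref{lem:cusp} and \ref{lem:expansion}. If $d_{H_\kappa(M)}\ge24$, both terms are bounded. If $d_{H_\kappa(M)}=0$, both have the form $Cp^{-1}+O(1)$ in the local parameter, with the same nonzero constant $C$. So $u$ is bounded at every cusp.

By Theorem \ref{thm:borcherds}(1), $|u|$ is invariant under some $\Gamma(N)$. It is therefore a bounded subharmonic function on a compact Riemann surface with finitely many points removed. Hence $|u|$ is constant, and so is $u$. This gives $f_1$ and $f_2$. The last assertion follows from the two cases above.
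\end{proof}

\begin{thm}\label{thm:genuszero}
Let $F$ be admissible, let $H$ be Lagrangian, and let $\xi_1,\xi_2$ generate $D/H$. Then $Z=Z_{H,\xi_1,\xi_2}$ is constant or a Hauptmodul. It is constant if $d_H>24$.
\end{thm}
\begin{proof}
Take $M$ from Lemma \ref{lem:lattice}, and compare Lemma \ref{lem:expansion} with Proposition \ref{prop:separate}. Only the coefficient of $p^0$ can depend on $\tau$. There are three cases.
\begin{enumerate}
\item If $d_H>24$, every $\phi_m$ is constant, and so is $Z$.
\item If $d_H=24$, then $\phi_1$ and $\phi_0+f_2$ are constant.
\item If $d_H=0$, then $\phi_0$ and $\phi_1+f_2$ are constant.
\end{enumerate}
Suppose $Z$ is not constant. Then it is a fractional linear function of $f_2$, and $f_2$ is not constant. Nor is $f_1$, since $\phi_0$ and $\phi_1$ are both nonzero. It suffices to show that $f_2$ is a Hauptmodul.

For $\gamma$ in a suitable $\Gamma(N)$ we have $f_1(\sigma)-f_2(\gamma\tau)=\epsilon(f_1(\sigma)-f_2(\tau))$ with $\epsilon$ constant. Since $f_1$ is not constant, $\epsilon=1$. So $f_2$ is invariant under $\Gamma(N)$, and likewise $f_1$. Both are meromorphic at the cusps, by Lemmas \ref{lem:expansion} and \ref{lem:cusp}. In particular $f_1(\HH)$ omits only finitely many complex numbers.

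Suppose $f_2(\tau)=f_2(\tau')=f_1(\sigma)$. Then $(\sigma,\tau)$ and $(\sigma,\tau')$ are zeros of $\Phi_M$. By Theorem \ref{thm:borcherds}(2) there are $\alpha,\alpha'\in GL_2^+(\Q)$ with $\sigma=\alpha\tau=\alpha'\tau'$ whose entire graphs consist of zeros. That is,
\begin{equation}\label{eq:graph}
f_1\circ\alpha=f_2=f_1\circ\alpha'.
\end{equation}
So $\alpha'^{-1}\alpha$ fixes $f_2$ and takes $\tau$ to $\tau'$.

Let $\Gamma$ be the stabilizer of $f_2$ in $PSL_2(\R)$. It is closed, and it is discrete because $f_2$ is not constant along any curve. It therefore contains $\Gamma(N)$ with finite index. We have shown that all but finitely many fibers of $f_2$ are single $\Gamma$-orbits. So $f_2$ has degree one on the compactified quotient.
\end{proof}

\noindent\textbf{Remark:} The logarithm of the product in Theorem \ref{thm:borcherds}(3) is a generating series for equivariant Hecke operators. When $d_H=0$, the separation of variables says that their values are polynomials in $Z$. This Hecke-monic property is a hypothesis in \cite{C12}. Here it is a consequence.

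\section{Holomorphic vertex operator algebras}

Let $V$ be holomorphic of central charge 24. We use the following known results.
\begin{enumerate}
\item[(V1)] The character of $V$ is $J+\dim V_1$, and $\dim V_1$ is zero or at least 24 \cite{DM04,DM06}.
\item[(V2)] For $g$ of finite order there is a unique irreducible $g$-twisted module $V(g)$. Its weights are rational, and the centralizer of $g$ acts on it projectively \cite{DLM00}. The function $\Tr(gq^{L_0-1}|V)$, evaluated at $-1/\tau$, is the character of $V(g)$ times a constant of absolute value one \cite[Section 5]{EMS20}.
\item[(V3)] For a finite abelian group $A\subset\Aut V$, the subalgebra $V^A$ is again rational and $C_2$-cofinite \cite{Mi15,CM16}.
\item[(V4)] Suppose also that $V(a)$ has positive weights for all $1\ne a\in A$. Then $V(a)=\bigoplus_\pi\pi\otimes W^{a,\pi}$, where $\pi$ runs over the irreducible projective representations of $A$ with the relevant cocycle, and the $W^{a,\pi}$ are the irreducible $V^A$-modules, each listed once \cite{DRX17}. The category of $V^A$-modules is the Drinfeld center of the category of $A$-graded vector spaces twisted by a 3-cocycle \cite{DNR21}.
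\item[(V5)] Let $W$ have central charge 24. Suppose that its irreducible modules are simple currents, and that those other than $W$ have positive weights. Then the weights modulo $\Z$ define a nondegenerate quadratic form on the fusion group $D$, and the characters form a modular function of type $D$. For each Lagrangian $H$, the sum $W_H$ of the modules in $H$ is a holomorphic vertex operator algebra \cite[Sections 3 and 4]{EMS20}.
\end{enumerate}
Our convention is that a vector $u$ with $gu=e(x)u$ acts on $V(g)$ by modes that raise $L_0$ by elements of $x+\Z$.

\subsection{Twisted modules}

M\"oller \cite{Mo18} showed that twisted modules have non-negative weights. We need strict positivity.

\begin{lem}\label{lem:positive}
If $a\neq1$ has finite order, then all weights of $V(a)$ are positive.
\end{lem}
\begin{proof}
Let $a$ have order $n$, let $V^j$ be its $e(j/n)$-eigenspace, and put $t_j(y)=\Tr(e^{-2\pi yL_0}|V^j)$. Each $V^j$ is nonzero because $V$ is simple. Choose a nonzero $u\in V^1$ of least weight $k$. Then $k\ge1$ and $L_1u=0$. The invariant bilinear form gives $u'\in V^{-1}$ of weight $k$ with $u_{(2k-1)}u'=\mathbf{1}$. The Borcherds identity yields
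\[ \operatorname{id}_V=\sum_{i=0}^{2k-1}(-1)^i\binom{2k-1}{i}\bigl[u_{(2k-1-i)},u'_{(i-1)}\bigr]. \]
So these finitely many modes have no common kernel. Each maps $V^j$ into $V^{j\pm1}$ and changes weights by at most $k$. Hence there is a constant $B$ with $t_j\le B(t_{j-1}+t_{j+1})$ for all $j$ and $0<y\le1$.

Applying this to the largest $t_j$, we find $\epsilon>0$ such that
\[ \Bigl|\sum_je(j/n)t_j(y)\Bigr|\le(1-\epsilon)\sum_jt_j(y)\qquad(0<y\le1). \]
By (V2), the character of $V(a)$ at $i/y$ is then at most $1-\epsilon$ times the character of $V$ at $i/y$. Letting $y\to0$ shows that $V(a)$ has no vector of weight at most zero.
\end{proof}

\begin{prop}\label{prop:orbifold}
Let $g,h$ be commuting automorphisms of finite order. Put $A=\langle g,h\rangle$ and $W=V^A$. Then $W$ satisfies the hypotheses of {\rm(V5)}. There are a Lagrangian $H\subset D$ with $V=W_H$, and elements $\xi_1,\xi_2$ generating $D/H$, such that $Z_V(g,h,\tau)$ is a nonzero constant multiple of $Z_{H,\xi_1,\xi_2}$.
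\end{prop}
\begin{proof}
By Lemma \ref{lem:positive}, (V4) applies. The commutator pairing of the projective action of $A$ on $V(a)$ is obtained by contracting the antisymmetrization of the 3-cocycle with $a$. This antisymmetrization is an alternating trilinear form on a group with two generators, so it is trivial. Hence every $\pi$ has dimension one, and there are $|A|^2$ irreducible modules $W^\gamma$, all simple currents. Those other than $W$ have positive weights.

The eigenspaces of $A$ on $V$ form a subgroup $H\cong\Hom(A,\C^\times)$ of $D$. It is isotropic of order $|A|$, hence Lagrangian. The bilinear form identifies $D/H$ with $A$, the class of $\xi$ acting on $W^\chi\subset V$ by $e((\chi,\xi))$. Choose $\xi_1,\xi_2$ representing $g,h$.

The module $V(g)$ is a sum of $|A|$ distinct modules $W^\gamma$. The fields of $W^\chi$ map $W^\gamma$ nontrivially to $W^{\gamma+\chi}$, so these $\gamma$ form a coset of $H$. The same fields raise weights by $(\chi,\gamma)$ modulo $\Z$, so the coset is $\xi_1+H$. The operator that acts on $W^\gamma$ by $e((\gamma,\xi_2))$ conjugates the field of $u$ to the field of $hu$. It is therefore a lift of $h$, and its graded trace is $Z_{H,\xi_1,\xi_2}$.
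\end{proof}

\subsection{The genus zero property}

\begin{thm}\label{thm:voa}
Let $g$ and $h$ be commuting automorphisms of $V$ of finite order with no common nonzero fixed vector in $V_1$. Then $Z_V(g,h,\tau)$ is constant or a Hauptmodul. It is constant if $\dim V_1>24$.
\end{thm}
\begin{proof}
Let $F$ be the vector of characters of the irreducible modules of $W=V^{\langle g,h\rangle}$. Its coefficients are dimensions, and $c_0(0)=\dim W_1=0$. For every Lagrangian $H'$, the sum $\sum_{\gamma\in H'}F_\gamma$ is the character of $W_{H'}$. By (V5) and (V1) it has the form $J+d_{H'}$ with $d_{H'}=0$ or $d_{H'}\ge24$. So $F$ is admissible. Apply Proposition \ref{prop:orbifold} and Theorem \ref{thm:genuszero}.
\end{proof}

\noindent\textbf{Remark:} The hypothesis on $V_1$ cannot be dropped. Lang \cite{L89} found elements of $Co_0$ with fixed vectors whose standard lifts to $V_\Lambda$ have graded traces that are not Hauptmoduln.

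\section{Conway's group}

Let $R=D_{12}\subset\R^{12}$. Write $R_0=R$, $R_v$, $R_s$, $R_c$ for its cosets in the dual lattice, with $R_s\cup R_c=(\Z+\frac12)^{12}$. For a translate $X$ of $R$, let $V_X$ be the corresponding Fock space. The group $\mathrm{Spin}(24)$ acts on the four spaces $V_{R_j}$. An element $x$ of its maximal torus $\R^{12}/R$ acts on vectors of charge $\lambda$ by $e((\lambda,x))$.

We use two facts from \cite{D07} and \cite{DMC15}. First, the inclusion $Co_0\subset SO(24)$ lifts to $\mathrm{Spin}(24)$. Second, for a suitable labelling of $R_s$ and $R_c$, the lifted group fixes an $N=1$ superconformal vector in $V_R\oplus V_{R_s}$. The Conway moonshine module is
\[ V^{s\natural}=V_R\oplus V_{R_c}. \]

Fix commuting $g,h\in Co_0$. Two commuting elements of a simply connected compact Lie group lie in a common maximal torus. So we may choose coordinates in which $g$ and $h$ are given by vectors $x,y\in\Q^{12}$. For rational $a,b$, define the Siegel function
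\begin{equation}\label{eq:siegel}
\begin{aligned}
S_{a,b}(\tau)&=q^{(a^2-a+1/6)/2}\prod_{n\ge0}\bigl(1-e(b)q^{n+a}\bigr)\bigl(1-e(-b)q^{n+1-a}\bigr)\\
&=\eta(\tau)^{-1}\sum_{k\in\Z}(-1)^ke(kb)q^{(k+a-1/2)^2/2}.
\end{aligned}
\end{equation}
The second equality is Jacobi's triple product. Up to a root of unity, $S_{a,b}$ depends only on $\pm(a,b)$ modulo $\Z^2$. It vanishes identically if $(a,b)\in\Z^2$, and has no zeros otherwise. Put
\[ \Pi(g,h,\tau)=\prod_{i=1}^{12}S_{x_i,y_i}(\tau). \]
This is zero exactly when $g$ and $h$ have a common nonzero fixed vector in $\Lambda$.

\subsection{The Leech lattice}

The group $\Aut V_\Lambda$ is an extension of $Co_0$ by $T=\Hom(\Lambda,\C^\times)$, and it acts on $(V_\Lambda)_1=\h=\Lambda\otimes\C$ through $Co_0$. Let $\hat g$ be a standard lift of $g$. It has finite order and fixes $e^\alpha$ for all $\alpha\in\Lambda^g$. Let $\pi:\h\to\h^g$ be the projection. We recall the structure of the twisted module from \cite{DL96} and \cite{BK04}.
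\begin{itemize}
\item $V_\Lambda(\hat g)=\mathcal{F}\otimes\Omega$, where $\mathcal F$ is the Fock space of the nonzero modes of $\h$.
\item $\Omega=\bigoplus_{\mu\in\pi(\Lambda)}\Omega_\mu$ under the zero modes $\h^g$. Each $\Omega_\mu$ is nonzero and finite dimensional. The weight of $\Omega_0$ is $\frac12\sum_i\{x_i\}(1-\{x_i\})$, where braces denote fractional parts.
\item The field of $e^\alpha$ is the product of exponentials of Heisenberg modes, a power of $z$, and an invertible operator $U_\alpha$ on $\Omega$. We have $U_\alpha\Omega_\mu=\Omega_{\mu+\pi(\alpha)}$ and $U_\alpha U_\beta\in\C^\times U_{\alpha+\beta}$.
\end{itemize}

An arbitrary lift of $h$ may fail to commute with $\hat g$, or may have trace zero. The next lemma avoids both problems.

\begin{lem}\label{lem:lift}
Suppose $g$ and $h$ have no common nonzero fixed vector in $\Lambda$. Then $h$ has a lift $\hat h$ of finite order, commuting with $\hat g$, such that $Z_{V_\Lambda}(\hat g,\hat h,\tau)$ is a nonzero constant multiple of $1/\Pi(g,h,\tau)$.
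\end{lem}
\begin{proof}
Take any lift of $h$. Its commutator with $\hat g$ is a character of $\Lambda$ that is trivial on $\Lambda^g$, because $h$ preserves $\Lambda^g$. Since $\C^\times$ is divisible, this character has the form $t\circ(1-g^{-1})$ with $t\in T$, which is the commutator of $t$ with $\hat g$. Dividing by $t$, we get a lift $h_1$ that commutes with $\hat g$.

Let $\phi$ be an operator on $V_\Lambda(\hat g)$ that implements $h_1$. It is the tensor product of the natural action of $h$ on $\mathcal F$ with an invertible operator $\phi_\Omega$ taking $\Omega_\mu$ to $\Omega_{h\mu}$.

The operators $U_\alpha$ with $\pi(\alpha)=0$ act irreducibly on $\Omega_0$. Indeed, an invariant subspace $\Omega'$ gives the submodule $\mathcal F\otimes\sum_\beta U_\beta\Omega'$, which meets $\Omega_0$ in $\Omega'$. By Burnside's theorem these operators span $\operatorname{End}\Omega_0$. So we can choose $\alpha$ with $\pi(\alpha)=0$ and
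\[ \Tr(\phi_\Omega U_\alpha|\Omega_0)\neq0. \]

Conjugation by $U_\alpha$ fixes the fields of $\h$ and multiplies the field of $e^\beta$ by a scalar $t_\alpha(\beta)$, where $t_\alpha\in T$. The field of $e^{g\beta}$ is a multiple of the continuation of the field of $e^\beta$ around $z=0$. Hence $t_\alpha$ is invariant under $g$, so it commutes with $\hat g$. These fields generate, so $U_\alpha$ implements $t_\alpha$.

Put $\hat h=h_1t_\alpha$. It commutes with $\hat g$ and is implemented by $\phi U_\alpha$. Some power of $\hat h$ lies in $T$ and is invariant under $g$ and $h$. Such characters form a finite group, so $\hat h$ has finite order.

The only vector of $\h^g$ fixed by $h$ is zero, so only $\mathcal F\otimes\Omega_0$ contributes to the trace. A common eigenvector in $\h$ with eigenvalues $e(a)$ and $e(b)$ contributes the factors $(1-e(b)q^r)^{-1}$ for $0<r\in a+\Z$. The leading exponent is
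\[ \tfrac12\sum_i\{x_i\}(1-\{x_i\})-1=-\tfrac12\sum_i\bigl(\{x_i\}^2-\{x_i\}+\tfrac16\bigr). \]
Comparing with \eqref{eq:siegel} gives the result.
\end{proof}

\begin{cor}\label{cor:siegel}
For all commuting $g,h\in Co_0$, the function $\Pi(g,h,\tau)$ is constant or a Hauptmodul.
\end{cor}
\begin{proof}
If there is a common fixed vector, then $\Pi=0$. Otherwise apply Theorem \ref{thm:voa} to the lifts in Lemma \ref{lem:lift}.
\end{proof}

\subsection{The Conway moonshine module}

The twisted modules of a lattice vertex algebra by an element of the torus are obtained by translating the lattice. Thus
\[ V^{s\natural}(g)=V_{R_s+x}\oplus V_{R_v+x}, \]
where we take the first summand to be even. The centralizer of $g$ in $\mathrm{Spin}(24)$ is connected, and its Lie algebra acts on each summand by zero modes. So the graded module does not depend on the choice of torus, and the centralizer acts projectively by even operators. Put
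\[ \Theta_j(x,y,\tau)=\eta(\tau)^{-12}\sum_{\lambda\in R_j}e((\lambda,y))\,q^{(\lambda+x,\lambda+x)/2}. \]
Multiplication by $e((\lambda,y))$ on vectors of charge $\lambda+x$ is a lift of $h$. Hence
\[ Z^s(g,h,\tau)=\Theta_s(x,y,\tau)-\Theta_v(x,y,\tau). \]

\begin{lem}\label{lem:susy}
There are a root of unity $\zeta$ and a constant $c$ with $Z^s(g,h,\tau)=\zeta\,\Pi(g,h,\tau)+c$.
\end{lem}
\begin{proof}
The cosets $R_s$ and $R_c$ consist of the vectors $(k_i-\frac12)_i$, and are distinguished by the parity of $\sum k_i$. So \eqref{eq:siegel} gives $\Theta_s-\Theta_c=\zeta\Pi$.

The space $V_{R_v+x}\oplus V_{R_c+x}$ is a module for $V_R\oplus V_{R_s}$, twisted by the product of $g$ and parity. The superconformal vector is fixed by $g$, so its field has an odd zero mode $G_0$ with $G_0^2=L_0-\frac12$. It is also fixed by $h$, so $G_0$ commutes with the lift of $h$. In every weight other than $\frac12$, the operator $G_0$ is an equivariant isomorphism between the two summands. Hence $\Theta_v-\Theta_c$ is constant.
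\end{proof}

\begin{thm}\label{thm:conway}
The generalized moonshine conjecture for $Co_0$ is true.
\end{thm}
\begin{proof}
Assertion (1) follows from Corollary \ref{cor:siegel} and Lemma \ref{lem:susy}. Assertion (2) holds by transport of structure.

For (3), write $Z(x,y,\tau)=\Theta_s-\Theta_v$. The vectors of $R_s$ and $R_v$ have odd norm, and $\eta^{12}$ changes sign under $\tau\mapsto\tau+1$. So
\[ Z(x,y,\tau+1)=e((x,x)/2)\,Z(x,x+y,\tau). \]
Poisson summation gives
\[ \Theta_j(x,y,-1/\tau)=\tfrac12e(-(x,y))\sum_k\epsilon_{jk}\Theta_k(y,-x,\tau), \]
where $\epsilon_{jk}=e((\lambda,\mu))$ for $\lambda\in R_j$ and $\mu\in R_k$. For $k=0,v,s,c$, these signs are $1,-1,1,-1$ when $j=s$, and $1,1,-1,-1$ when $j=v$. So
\[ Z(x,y,-1/\tau)=e(-(x,y))\,Z(y,-x,\tau). \]
This proves (3) for a set of generators of $SL_2(\Z)$.

For (4), put $\Pi_0=q^{-1/2}\prod_{n>0}(1-q^{n-1/2})^{24}$, so that the supercharacter is $\Pi_0+24$. By \eqref{eq:siegel}, $\Pi(g,h,\tau)$ has a pole of order $\frac12$ only if every $x_i$ lies in $\Z+\frac12$. This means $g=-1$. Then $\Pi$ is a multiple of $q^{-1/2}\prod_{n>0}\det(1-hq^{n-1/2})$, and this product must equal $\Pi_0$ plus a constant. It has no zeros on $\HH$, whereas $\Pi_0$ takes every nonzero value. So the constant is zero. Comparing constant terms gives $\Tr h=24$, and hence $h=1$.
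\end{proof}

\subsection{Comparison with the monster}

We use one more known result, from \cite{C18}. Let $a$ be a lift to $V_\Lambda$ of a fixed-point-free element of $Co_0$. Suppose that all weights of $V_\Lambda(a)$ exceed one, and that the cyclic orbifold by $a$ exists and has no vectors of weight one. Then this orbifold is isomorphic to $V^\natural$.

\begin{thm}\label{thm:monster}
If $Z^s(g,h,\tau)$ is not constant, then it equals $c_1Z_{V^\natural}(g',h',\gamma\tau)+c_2$ for some commuting $g',h'\in\MM$, some $\gamma\in GL_2^+(\Q)$ and some constants $c_1,c_2$.
\end{thm}
\begin{proof}
Take $\hat g,\hat h$ from Lemma \ref{lem:lift}. Let $W$, $H$, $M$, $f_1$ and $f_2$ be as in Proposition \ref{prop:orbifold} and the proof of Theorem \ref{thm:genuszero}. Here $d_H=24$. By case (2) of that proof, $\Pi$ is proportional to $\phi_0$, so $Z^s$ is an affine function of $f_2$.

Choose a cusp $\kappa$ at which $f_2$ has a pole, and put $H'=H_\kappa(M^t)$ and $V'=W_{H'}$. Proposition \ref{prop:separate} for $M^t$ gives $V'_1=0$. Apply Lemma \ref{lem:cusp} to $M^t$ at $\kappa$. A marking of the resulting lattice defines commuting automorphisms $g',h'$ of $V'$ with fixed subalgebra $W$. By case (3) of the proof of Theorem \ref{thm:genuszero}, $f_1(\beta\tau)$ is an affine function of $Z_{V'}(g',h',\tau)$. In view of \eqref{eq:graph}, it remains to show that $V'\cong V^\natural$.

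Put $K=H\cap H'$. The subgroups $H$ and $H'$ come from the planes $I_\infty$ and $I_\kappa^t$, which meet in a line. So $H/K$ is cyclic. Hence the sum of the modules in $K$ is the fixed subalgebra of a single automorphism $a$ of $V_\Lambda$. Its fusion group is $K^\perp/K=H/K\oplus H'/K$, so $V'$ is the cyclic orbifold of $V_\Lambda$ by $a$. Since $V_\Lambda^a\subset V'$, the automorphism $a$ fixes no nonzero vector of $\h$.

Finally, repeat the construction for the pair $(a,1)$. In Lemma \ref{lem:lattice} we may take $\xi_1$ to be a generator of $H'/K$, with $\xi_2=0$ and all $a_{ij}=0$. Call the resulting lattice $M_a$. The vector $(1,0,0,0)$ represents $\xi_1$, so $H_\infty(M_a^t)=H'/K$. By Proposition \ref{prop:separate}, the function $f_2$ of $M_a$ has a pole at $i\infty$. By case (2) of the proof of Theorem \ref{thm:genuszero}, the character of $V_\Lambda(a)$ tends to zero there. So all its weights exceed one, and \cite{C18} gives $V'\cong V^\natural$.
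\end{proof}

\subsection{An example}

View $\Lambda$ as the complex Leech lattice in $\C^{12}$, and let $\omega=e(1/3)$. Let $g$ be multiplication by $\omega$. A suitable word of the ternary Golay code gives a diagonal automorphism $h$ with six entries $1$ and six entries $\omega$. The group $\langle g,h\rangle\cong(\Z/3\Z)^2$ is not cyclic and does not contain $-1$, so this pair is not equivalent to one treated in \cite{DMC15}. We have
\[ \Pi(g,h,\tau)=S_{1/3,0}(\tau)^6\,S_{1/3,1/3}(\tau)^6 . \]

The four cusps of $\Gamma(3)$ correspond to the subgroups generated by $g$, $gh$, $h$ and $g^{-1}h$. By \eqref{eq:siegel}, the leading exponents of $\Pi$ at these cusps are $-\frac13$, $-\frac13$, $\frac13$ and $\frac13$. Since $\Gamma(3)$ is generated by parabolic elements, $\Pi$ is a function of degree two on $X(3)$. The involution of this double cover exchanges the two poles and exchanges the two zeros, so it lies in $PSL_2(\Z/3\Z)\cong A_4$. Thus $\Pi$ is a Hauptmodul for a subgroup of index six in $PSL_2(\Z)$, in agreement with Theorem \ref{thm:conway}.

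\section{Open problems}

\begin{enumerate}
\item Our proof shows that the invariance groups have genus zero without naming them. Which Hauptmoduln occur for $Co_0$, and which commuting pairs of the monster arise in Theorem \ref{thm:monster}?

\item The gap condition $d_H\notin(0,24)$ enters through the structure theory of weight one Lie algebras. Does it follow from the other admissibility conditions? If not, what replaces the genus zero property when it fails?

\item We reached $V^{s\natural}$ through the bosonic theory $V_\Lambda$. Can the same functions be controlled by twisted versions of the Lie superalgebra of \cite{HPV19}?

\item Fusion categories act on holomorphic vertex operator algebras, and their fixed subalgebras also have characters with non-negative coefficients. These characters need not transform by a Weil representation. Is there a form of Proposition \ref{prop:separate} for them?
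\end{enumerate}

\begin{thebibliography}{DMC15}

\bibitem[BK04]{BK04} B. Bakalov and V. Kac, \emph{Twisted modules over lattice vertex algebras}, in Lie Theory and Its Applications in Physics V, World Scientific, 2004.

\bibitem[B92]{B92} R. Borcherds, \emph{Monstrous moonshine and monstrous Lie superalgebras}, Invent. Math. 109 (1992).

\bibitem[B98]{B98} R. Borcherds, \emph{Automorphic forms with singularities on Grassmannians}, Invent. Math. 132 (1998).

\bibitem[C12]{C12} S. Carnahan, \emph{Generalized moonshine II: Borcherds products}, Duke Math. J. 161 (2012); arXiv:0908.4223.

\bibitem[C16]{C16} S. Carnahan, \emph{Generalized moonshine IV: Monstrous Lie algebras}, arXiv:1208.6254.

\bibitem[C18]{C18} S. Carnahan, \emph{51 constructions of the Moonshine module}, Commun. Number Theory Phys. 12 (2018).

\bibitem[CM16]{CM16} S. Carnahan and M. Miyamoto, \emph{Regularity of fixed-point vertex operator subalgebras}, arXiv:1603.05645.

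\bibitem[CN79]{CN79} J. Conway and S. Norton, \emph{Monstrous moonshine}, Bull. London Math. Soc. 11 (1979).

\bibitem[DL96]{DL96} C. Dong and J. Lepowsky, \emph{The algebraic structure of relative twisted vertex operators}, J. Pure Appl. Algebra 110 (1996).

\bibitem[DLM00]{DLM00} C. Dong, H. Li and G. Mason, \emph{Modular-invariance of trace functions in orbifold theory and generalized moonshine}, Comm. Math. Phys. 214 (2000).

\bibitem[DM04]{DM04} C. Dong and G. Mason, \emph{Holomorphic vertex operator algebras of small central charge}, Pacific J. Math. 213 (2004).

\bibitem[DM06]{DM06} C. Dong and G. Mason, \emph{Integrability of $C_2$-cofinite vertex operator algebras}, Int. Math. Res. Not. (2006).

\bibitem[DNR21]{DNR21} C. Dong, S.-H. Ng and L. Ren, \emph{Orbifolds and minimal modular extensions}, arXiv:2108.05225.

\bibitem[DRX17]{DRX17} C. Dong, L. Ren and F. Xu, \emph{On orbifold theory}, Adv. Math. 321 (2017).

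\bibitem[DSW23]{DSW23} T. Driscoll-Spittler, N. Scheithauer and J. Wilhelm, \emph{Reflective modular varieties and their cusps}, arXiv preprint, 2023.

\bibitem[D07]{D07} J. Duncan, \emph{Super-moonshine for Conway's largest sporadic group}, Duke Math. J. 139 (2007).

\bibitem[DMC15]{DMC15} J. Duncan and S. Mack-Crane, \emph{The moonshine module for Conway's group}, Forum Math. Sigma 3 (2015).

\bibitem[EMS20]{EMS20} J. van Ekeren, S. M\"oller and N. Scheithauer, \emph{Construction and classification of holomorphic vertex operator algebras}, J. Reine Angew. Math. 759 (2020).

\bibitem[HPV19]{HPV19} S. Harrison, N. Paquette and R. Volpato, \emph{A Borcherds--Kac--Moody superalgebra with Conway symmetry}, Comm. Math. Phys. 370 (2019).

\bibitem[L89]{L89} M.-L. Lang, \emph{On a question raised by Conway--Norton}, J. Math. Soc. Japan 41 (1989).

\bibitem[Mi15]{Mi15} M. Miyamoto, \emph{$C_2$-cofiniteness of cyclic-orbifold models}, Comm. Math. Phys. 335 (2015).

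\bibitem[Mo18]{Mo18} S. M\"oller, \emph{Orbifold vertex operator algebras and the positivity condition}, arXiv preprint, 2018.

\bibitem[N87]{N87} S. Norton, \emph{Generalized moonshine}, Proc. Sympos. Pure Math. 47, Part 1 (1987).

\bibitem[PPV16]{PPV16} N. Paquette, D. Persson and R. Volpato, \emph{Monstrous BPS-algebras and the superstring origin of moonshine}, Commun. Number Theory Phys. 10 (2016).

\bibitem[Q81]{Q81} L. Queen, \emph{Modular functions arising from some finite groups}, Math. Comp. 37 (1981).

\bibitem[SWW23]{SWW23} K. Sun, H. Wang and B. Williams, \emph{Hyperbolization of affine Lie algebras}, arXiv preprint, 2023.

\bibitem[T95]{T95} M. Tuite, \emph{On the relationship between monstrous moonshine and the uniqueness of the moonshine module}, Comm. Math. Phys. 166 (1995).

\end{thebibliography}

\end{document}
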